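\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
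\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\hc}{\widehat c}
\newcommand{\olog}{\omega_{\log}}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\tpsi}{\widetilde\psi}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gl}{gl}

\begin{document}
\title[Virasoro constraints with Hochschild coefficients]{Virasoro constraints with Hochschild coefficients in quantum singularity theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a sequence of differential operators to every Hochschild cohomology class of an admissible Landau--Ginzburg pair $(W,G)$, including the classes in twisted sectors. For the algebraic FJRW theory of every such pair we prove that (1) all these operators annihilate the total ancestor potential, and (2) the classes of positive level give relations in the cohomology of the moduli spaces of stable curves, that is, symmetries of the cohomological field theory in Givental's group. The Virasoro conjecture of He and Shen for this theory is the case of the unit class. The proof applies Bott's residue formula to a Schiffer variation.
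\end{abstract}

\maketitle
{\hypersetup{linkcolor=black}\setcounter{tocdepth}{2}\tableofcontents}

\setcounter{section}{-1}
\section{Introduction}

The Virasoro conjecture of Eguchi--Hori--Xiong and Katz \cite{EHX, Ge} predicts a sequence of linear differential equations for the Gromov--Witten potential of a projective manifold. He and Shen \cite[Conjecture 0.6]{HS} formulated its counterpart for the quantum singularity theories of a Landau--Ginzburg (LG) pair $(W,G)$, which were constructed in \cite{FJR, PV, KL}. For three pairs related to elliptic curves they found two further sequences of equations, transported from the work of Okounkov and Pandharipande \cite{OP}.

We show that these equations belong to one system, which exists for every admissible pair. It has two sequences of operators for each Hochschild cohomology class of the pair, and part of it holds already before integration over $\Mbar_{g,r}$. We work with the algebraic theory defined by the fundamental matrix factorization of Polishchuk and Vaintrob \cite{PV}, written in twisted Hodge cohomology as in \cite{FK}.

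\subsection{Admissible LG pairs and Hochschild classes}
Let $W:\C^n\to\C$ be a quasi-homogeneous polynomial of degree one with weights $q_i\in(0,\frac12]$, nondegenerate in the sense of \cite{FJR}. Thus the origin is its only critical point, and it has no monomial $x_ix_j$ with $i\ne j$. Let $G$ be a group of diagonal symmetries of $W$ containing $J=(e^{2\pi\sqrt{-1}q_i})_i$. Put
$$\hc=\sum_i(1-2q_i),\qquad s=\frac{3-\hc}{2}.$$
For $\gamma\in G$ write $\gamma=(e^{2\pi\sqrt{-1}\theta_i(\gamma)})_i$ with $0\le\theta_i(\gamma)<1$. Let $W_\gamma$ be the restriction of $W$ to $\Fix(\gamma)$, and put $N_\gamma=\dim\Fix(\gamma)$ and $\iota_\gamma=\sum_i(\theta_i(\gamma)-q_i)$.

\subsubsection{The state space}
The state space is
$$\cH=\bigoplus_{\gamma\in G}\cH_\gamma,\qquad \cH_\gamma=\big(\Jac(W_\gamma)\,d\bx_\gamma\big)^G .$$
A homogeneous element $\phi=f\,d\bx_\gamma|\gamma\rangle$ has parity $N_\gamma$, weight $\wt\phi=\deg f+\sum_{\theta_i=0}q_i$, and bidegree
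$$\mu^+(\phi)=\wt\phi+\iota_\gamma-\frac{\hc}2,\qquad
\mu^-(\phi)=N_\gamma-\wt\phi+\iota_\gamma-\frac{\hc}2 .$$
The algebraic FJRW theory, recalled in Section \ref{sec-theory}, is a cohomological field theory (CohFT) $\Lambda_{g,r}:\cH^{\otimes r}\to H^*(\Mbar_{g,r})$ with a flat identity $\one\in\cH_J$. Its pairing is $(\phi,\phi')=\Lambda_{0,3}(\phi,\phi',\one)$. We fix a homogeneous basis $\{\phi_\alpha\}$ and write $\sum_\alpha\phi^\alpha\otimes\phi_\alpha$ for the inverse of the pairing. The total ancestor potential is
$$\cA_{W,G}=\exp\sum_{2g-2+r>0}\frac{\hbar^{2g-2}}{r!}\int_{\Mbar_{g,r}}\Lambda_{g,r}\big(\mathbf t(\psi_1),\dots,\mathbf t(\psi_r)\big),\qquad \mathbf t(z)=\sum_{m,\alpha}t_m^\alpha\phi_\alpha z^m.$$

\subsubsection{Hochschild classes}
Let $\partial_\gamma$ be the wedge product of the vectors $\partial/\partial x_i$ with $\theta_i(\gamma)\neq0$.

\begin{definition}[Hochschild classes]
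A \emph{Hochschild class} is an element of
$$\cB=\bigoplus_{\gamma\in G}\big(\Jac(W_\gamma)\,\partial_\gamma\big)^G .$$
A homogeneous class $a=f\partial_\gamma$ has parity $n-N_\gamma$ and \emph{level}
\begin{equation}\label{level}
h=h(f,\gamma):=\deg f+\sum_{\theta_i(\gamma)\ne0}\big(1-\theta_i(\gamma)-q_i\big).
\end{equation}
\end{definition}

The space $\cB$ is the Hochschild cohomology of the category of $G$-equivariant matrix factorizations of $W$; see \cite{Sh}. The level is a non-negative integer (Lemma \ref{lem-level}).

In Section \ref{sec-operators} we let each $a\in\cB$ act on $\cH$ by a three-point function, which has the following form. Let $a=f_0\partial_{\gamma_0}$ and $\phi_j=f_j\,d\bx_{\gamma_j}|\gamma_j\rangle$ for $j=1,2$. Let $V_0$ be the common fixed space of $\gamma_0,\gamma_1,\gamma_2$. For $e=1,2$, let $I_e$ be the set of $i$ such that the three numbers $\theta_i(\gamma_j)$ are nonzero and have sum $e$. Then $(a\phi_1,\phi_2)$ vanishes unless $\gamma_0\gamma_1\gamma_2=1$ and $|I_1|=|I_2|$, in which case
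\begin{equation}\label{action}
(a\phi_1,\phi_2)=c\,\Res_{W|_{V_0}}\Big[f_0f_1f_2\,\det\big(\partial_i\partial_jW\big)_{i\in I_1,\,j\in I_2}\Big].
\end{equation}
Here $c$ is a nonzero constant that depends only on the sectors and the degrees. An untwisted class $f\in\Jac(W)^G$ acts on $\cH_\gamma$ as multiplication by $f|_{\Fix(\gamma)}$.

The state space has a complex conjugation $\kappa$ that exchanges $\mu^+$ and $\mu^-$ (Lemma \ref{lem-real}). We write $\bar a=\kappa a\kappa$ for the conjugate operator.

\subsection{Virasoro operators with Hochschild coefficients}
Let $(x)_m=x(x+1)\cdots(x+m-1)$. Let $\partial_m(\phi)$ be the derivative that inserts $\tau_m(\phi)=\phi\psi^m$ into a correlator; it is zero for $m<0$. To keep Koszul signs out of the formulas, we extend scalars to an exterior algebra and take $a$ and all insertions to be even.

\begin{definition}[Virasoro operators of a Hochschild class]\label{def-op}
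For $a\in\cB$ of level $h$ and $k\ge-1$, put
\begin{align*}
L_k^-[a]:={}&-(s)_{k+1}\,\partial_{k+h+1}(a\one)
+\sum_{m,\alpha}\big(\mu^-_\alpha+m+\tfrac12\big)_{k+1}\,t_m^\alpha\,\partial_{m+k+h}(a\phi_\alpha)\\
&+\frac{\hbar^2}2\sum_{i+j=k+h-1}\sum_\alpha(-1)^{i+1}\big(\mu^-_\alpha-i-\tfrac12\big)_{k+1}\,\partial_i(\phi^\alpha)\,\partial_j(a\phi_\alpha)\\
&+\frac{\delta_{k+h,-1}}{2\hbar^2}\,(at_0,t_0)+\delta_{k,0}\,\epsilon(a)\,\frac{s\,\chi_{W,G}}{24}.
\end{align*}
Here $\mu^-_\alpha=\mu^-(\phi_\alpha)$, $t_0=\mathbf t(0)$, $\chi_{W,G}$ is the superdimension of $\cH$, and $\epsilon(a)$ is the coefficient of the unit class $1\in\Jac(W)$ in $a$. The operator $L_k^+[a]$ is given by the same formula with $\mu^+$, $\bar a$ and $\overline{\epsilon(a)}$ in place of $\mu^-$, $a$ and $\epsilon(a)$.
\end{definition}

By the supertrace formula of \cite{HS}, $L_k^+[1]$ is the Virasoro operator $L_k$ of He and Shen. In the second-order term we have placed the grading on the index prescribed by quantization, as in \cite[(2.4)]{LW}.

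\subsection{Main results}

\subsubsection{Constraints on the potential}
\begin{theorem}\label{thm-main}
For every admissible LG pair $(W,G)$, every homogeneous Hochschild class $a$ and every $k\ge-1$,
$$L_k^+[a]\,\cA_{W,G}=L_k^-[a]\,\cA_{W,G}=0 .$$
\end{theorem}

\begin{corollary}\label{cor-main}
Let $(W,G)$ be an admissible LG pair.
\begin{enumerate}
\item The Virasoro conjecture of \cite{HS} holds for its algebraic FJRW theory.
\item For $f\in\Jac(W)^G$ and $a\in\cB$, we have $\big[L^\pm_k[f],L^\pm_l[a]\big]=(k-l)L^\pm_{k+l}[fa]$.
\item If $G\le{\rm SL}_n(\C)$, then $\cB$ acts faithfully. For each $k$ and each sign, Theorem \ref{thm-main} then gives $\dim\cH$ linearly independent constraints.
\end{enumerate}
\end{corollary}

\begin{example}
Let $W=x_1^d+\dots+x_d^d$ with $d\geq3$, and $G=\langle J\rangle$. For $1\le m\le d-1$, the class $\partial_{J^{-m}}$ has level $m-1$. Up to nonzero constants it acts by
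$$1|J^m\rangle\mapsto\Hess(W)\,d\bx|J^0\rangle,\qquad d\bx|J^0\rangle\mapsto1|J^{-m}\rangle .$$
So its constraints mix the narrow and the broad sectors. For $d=3$ and $m=1$, the operators $L_k^-[a]$ and $L^+_k[a]$ are the additional operators $D_k$ and $\bar D_k$ of \cite{HS}, up to the normalization of the basis.
\end{example}

\subsubsection{Constraints on the cohomological field theory}
Let $\gl$ be the map to $\Mbar_{g,r}$ that glues two markings $+$ and $-$. Its source is the disjoint union of $\Mbar_{g-1,r+2}$ and of the products indexed by all ordered splittings of the genus and the markings. On a product, $\Lambda$ denotes the product of the classes of the two factors.

\begin{theorem}\label{thm-class}
Let $a$ be a Hochschild class of level $h\ge1$. Then $a\one=0$, and in $H^*(\Mbar_{g,r})$ we have
$$\sum_{l=1}^r\psi_l^{h-1}\Lambda_{g,r}(\phi_1,\dots,a\phi_l,\dots,\phi_r)
=\frac12\sum_{i+j=h-2}\sum_\alpha(-1)^i\gl_*\Big(\psi_+^i\psi_-^j\,\Lambda(\phi_1,\dots,\phi_r,\phi^\alpha,a\phi_\alpha)\Big).$$
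The same holds for $\bar a$.
\end{theorem}

In the language of \cite{Gi, Te}, the CohFT $\Lambda$ is fixed by the $R$-matrices $\exp(z^{h-1}a)$ and $\exp(z^{h-1}\bar a)$. For $h=1$ these are linear automorphisms of the theory.

\begin{remark}
The analytic theory of \cite{FJR} and the theory of \cite{KL} are expected to be equivalent to the algebraic one. We do not address this equivalence, and we prove our theorems only for the algebraic theory. We also do not compare the action \eqref{action} with the cap product on Hochschild homology.
\end{remark}

\subsubsection{Earlier work and the method}
He and Shen \cite{HS} proved their conjecture for invertible polynomials with the maximal group, for five pairs in two variables, and for certain pairs of Calabi--Yau type. Francis, He and Shen \cite{FHS} added more pairs in two variables. These proofs use semisimplicity \cite{Gi, Te}, a degree count, or the correspondence with the elliptic curve \cite{LSZ, OP}. Guo and Zhang \cite{GZ} treat homogeneous CohFTs in genus zero and in the semisimple case.

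In Gromov--Witten theory, proofs of the Virasoro conjecture have recently been announced for complete intersections \cite{OAI} and for all projective manifolds \cite{LW}. From Liu and Wang \cite{LW} we take the idea of working on the universal curve in coherent Hodge cohomology, and our trace is related to their cofactor map. We use none of the results of these two preprints.

Our proof has two steps. First we write the FJRW class as a trace on the derived space of sections of the critical locus of $W$. This formula still makes sense when the line bundle $\olog$ in the definition of a spin structure is replaced by another line bundle. It is a version in all genera of the twist by the $R$-symmetry in the elliptic genus of an LG model \cite{Wi}. Next we take this line bundle to be $\olog(-y)$, where $y$ is a point infinitely near a marking. The FJRW class becomes an equivariant class for the Schiffer variation at $y$. Bott's residue formula \cite{Bo, CL} for this vector field gives the constraints.

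\medskip
\paragraph*{\bf Plan of the paper}
Section \ref{sec-crit} expresses the FJRW classes through derived critical loci. Section \ref{sec-hh} introduces Hochschild insertions and their equivariant deformation. Section \ref{sec-bott} contains the residue formula and the proofs of the main results.

\section{FJRW classes and derived critical loci}\label{sec-crit}

Let $\Gamma\le(\C^*)^n$ be generated by $G$ and the torus $\{(e^{q_1\tau},\dots,e^{q_n\tau}):\tau\in\C\}$. It rescales $W$ by a character $\nu$ with kernel $G$. A $\Gamma$-bundle on a family of twisted curves $\pi:C\to S$ gives a vector bundle $\cV=\bigoplus_iL_i$ and a line bundle $\cK$ associated with $\nu$. The differential of $W$ is a fiberwise polynomial map
$$dW:\cV\to\cV':=\cV^\vee\otimes\cK .$$
All monodromies will lie in $G$. At a marking with monodromy $\gamma$, a local generator of the sections of $L_i$ vanishes to order $\theta_i(\gamma)$ in a coordinate of the coarse curve. A \emph{spin structure} is a $\Gamma$-bundle with an isomorphism $\cK\cong\olog$.

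\subsection{The algebraic FJRW theory}\label{sec-theory}
Let $S$ be the moduli stack of stable spin curves of genus $g$ with monodromies $\gamma_1,\dots,\gamma_r$, rigidified at the markings. It is smooth and proper, and it is flat and quasi-finite over $\Mbar_{g,r}$. We write $\av$ for the trace map on differential forms from $S$ to $\Mbar_{g,r}$, divided by the degree and multiplied by $|G|^g$. Put $U=\bigoplus_j\Fix(\gamma_j)$ and $W_U=\sum_jW_{\gamma_j}$.

Polishchuk and Vaintrob \cite[Section 4.2]{PV} construct the following data; see also \cite[Section 3]{FK}.
\begin{itemize}
\item A resolution $R\pi_*\cV=[A\to B]$ by vector bundles, with a surjection $A\to U$ that represents evaluation at the markings.
\item On the total space of $A$, the tautological section $\beta$ of $B$ and a section $\alpha$ of $B^\vee$ with $\langle\alpha,\beta\rangle=W_U$. Both are quasi-homogeneous with positive weights, and their common zero locus is $S$.
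\end{itemize}
The section $\alpha$ comes from the residue theorem. The derived zero locus of $\beta$ is the derived space of sections $x$ of $\cV$. It has odd coordinates $\xi$ with differential $Q\xi=\beta$. The function $\widehat W=\langle\alpha,\xi\rangle$ represents the null-homotopy of $W_U$ given by the residue theorem for the differential $W(x)$.

Choose Hermitian metrics. The Mathai--Quillen Thom form of $B$ \cite{MQ} is a real form. Pull it back by the section $\beta-\alpha^*$, multiply by $e^{-W_U-\overline W_U}$, and call the result $\cU$. This is $e^{-|\alpha|^2-|\beta|^2}$ times a form that is polynomial along the fibers, and it is closed under $\bar\partial+dW_U$. By the formula of \cite{MQ} for the Chern character of a Koszul complex, $\cU$ represents the Chern character of the matrix factorization $\{-\alpha,\beta\}$ times the Todd class of $B$. We take the resulting formula as the definition of the theory:
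\begin{equation}\label{def-lambda}
\Lambda_{g,r}(\phi_1,\dots,\phi_r)=\av\int_{A/S}\cU\wedge\phi_1\wedge\dots\wedge\phi_r\ \in\ \bigoplus_{p,q}H^q(\Mbar_{g,r},\Omega^p)=H^*(\Mbar_{g,r}).
\end{equation}
The CohFT axioms are known \cite{PV, FK}. They also follow from Lemmas \ref{lem-zero} and \ref{lem-split} below.

A \emph{rescaling} replaces $\Lambda_{g,r}(\phi_1,\dots,\phi_r)$ by $c^{g-1}\Lambda_{g,r}(R\phi_1,\dots,R\phi_r)$, where $R$ acts on $\cH_\gamma$ as $c_\gamma c_0^{\,\mu^-}$ and all constants are nonzero. Our statements are invariant under rescaling, if $\one$, the pairing and the operators are transported along. By Riemann--Roch, $-\chi(\cV)=\hc(g-1)+\sum_j\iota_{\gamma_j}$. Invariance of the fiber integral under the circle in $\Gamma$ shows that \eqref{def-lambda} has holomorphic degree
$$p=\hc(g-1)+\sum_j\big(\mu^-(\phi_j)+\hc/2\big).$$
So multiplication by fixed constants raised to the powers $\chi(\cV)$, $\dim U$ and $p$ is a rescaling. This absorbs the signs and the powers of $2\pi\sqrt{-1}$ by which normalizations differ.

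\begin{lemma}\label{lem-real}
There is an antilinear involution $\kappa$ of $\cH$ that preserves each $\cH_\gamma$, exchanges $\mu^+$ and $\mu^-$, and satisfies $\overline{\Lambda_{g,r}(\phi_1,\dots,\phi_r)}=\Lambda_{g,r}(\kappa\phi_1,\dots,\kappa\phi_r)$.
\end{lemma}
\begin{proof}
We use the $L^2$ Hodge theory of a nondegenerate quasi-homogeneous polynomial \cite{LiW}. Every class in $\Jac(W_\gamma)d\bx_\gamma$ has a unique harmonic representative for $\bar\partial-dW_\gamma$. It is a rapidly decreasing form of degree $N_\gamma$, and the space of harmonic forms is stable under conjugation. Let $\kappa$ be this conjugation.

Give a form of holomorphic degree $p$ and weight $e$ under the circle the charge $e-p+N_\gamma$. The charge is preserved by $\bar\partial-dW_\gamma$ and its adjoint, and it equals $\wt$ on holomorphic top forms. On forms of degree $N_\gamma$, conjugation replaces a charge $c$ by $N_\gamma-c$. Hence $\kappa$ exchanges $\mu^+$ and $\mu^-$.

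A class and its harmonic representative differ by the differential of a form of polynomial growth, by the usual contraction with the gradient at infinity. Since $\cU$ decreases rapidly, we may use harmonic representatives in \eqref{def-lambda}. As $\cU$ is real, the conjugate of the resulting $\bar\partial$-closed form on $S$ is the form defined by the $\kappa\phi_j$. So both forms are closed under $\partial$ and $\bar\partial$, and they represent conjugate classes.
\end{proof}

\subsection{A trace on the space of critical sections}
In this subsection $S$ is any Deligne--Mumford stack of finite type, possibly nonreduced. All fiber products and functors are derived.

Let $E$ be a perfect complex on $S$ of amplitude $[0,1]$. Let $Y$ be its total space, so that $\cO_Y=\Sym E^\vee$, and put $[E]=\det E[-\operatorname{rank}E]$. The Koszul complex gives $R\mathcal Hom_{\cO_Y}(\cO_S,\cO_Y)=[E]$. We obtain canonical maps
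$$\delta_E:[E]\to\cO_Y,\qquad \textstyle\int_E:R\Gamma_S\,\cO_Y\to[E],\qquad \int_E\circ\,\delta_E={\rm id}.$$
The first is the evaluation map, and it is $\cO_Y$-linear. In the second, $R\Gamma_S$ is local cohomology along the zero section. The map $\delta_E$ identifies $[E]$ with the component of extreme weight for the scaling of $E$, and $\int_E$ is the projection to this component.

These maps are explicit if $E=[A\to B]$. Resolve $\cO_S$ over $\cO_Y$ by adjoining generators $\zeta$ of degree $-1$ and $v$ of degree $-2$, indexed by bases of $A^\vee$ and $B^\vee$. Then
\begin{equation}\label{delta}
\delta_E(F)=\text{the coefficient of }\textstyle\prod\zeta\text{ in }F|_{v=0}\cdot\prod Qv .
\end{equation}
The map $\int_E$ takes the coefficient of the product of the odd coordinates, and then the residue along the fibers of $A$. Both maps commute with base change and with direct sums.

Now take a family of curves with a $\Gamma$-bundle, with no condition on $\cK$. Put $E=R\pi_*\cV$ and $E'=R\pi_*\cV'$. The map $dW$ induces a map $\sigma:Y\to Y'$ of total spaces. Its zero locus $\cX=Y\times_{Y'}S$ is the derived space of sections of the bundle with fiber $\Crit(W)$. Since the critical point of $W$ is isolated, $\cO_\cX$ is supported on the zero section of $Y$.

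\begin{definition}[The trace]
Put $\DD=[E]\otimes[E']^{-1}$ and $\tau=\int_E\circ\,\sigma^*\delta_{E'}:\cO_\cX\to\DD$.
\end{definition}

We need to know how $\tau$ changes when linear conditions are imposed. Let $\tilde\sigma:\widetilde Y\to\widetilde Y'$ be as above, with zero locus $\widetilde\cX$ and trace $\tilde\tau$. Let $U_1\subset U_0$ and $U_1'\subset U'_0$ be subbundles of the same corank in two vector bundles, with equations $\ell=0$ and $\ell'=0$. Let $\sigma_0:U_0\to U_0'$ be a polynomial map with $\ell'\circ\sigma_0=H\ell$, where $H$ is a matrix of functions on $U_0$. Suppose that linear maps $\widetilde Y\to U_0$ and $\widetilde Y'\to U_0'$ intertwine $\tilde\sigma$ and $\sigma_0$. Let
$$\sigma:Y=\widetilde Y\times_{U_0}U_1\longrightarrow Y'=\widetilde Y'\times_{U'_0}U'_1$$
be the induced map.

\begin{lemma}\label{lem-cut}
The composition of the restriction $\cO_{\widetilde\cX}\to\cO_\cX$ with $\tau$ is equal to $\tilde\tau(\det H\cdot{-})$.
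\end{lemma}
\begin{proof}
Let $Z\subset\widetilde Y$ be the zero locus of $\ell'\circ\sigma_0$. Let $\delta_Y:\cO_Y\to\cO_{\widetilde Y}$ and $\delta_Z:\cO_Z\to\cO_{\widetilde Y}$ take the top coefficient in the Koszul complexes of $\ell$ and of $H\ell$. Here we omit the determinant twists. The matrix $H$ defines a map of Koszul complexes $\rho:\cO_Z\to\cO_Y$, and $\delta_Y\rho=\det H\cdot\delta_Z$.

Let $\delta':\cO_{\widetilde\cX}\to\cO_Z$ be the pull-back of $\delta_{E'}$ along $Z\to Y'$. Transitivity of the evaluation maps gives $\tilde\sigma^*\delta_{\widetilde E'}=\delta_Z\delta'$ and $\delta_{\widetilde E}=\delta_Y\delta_E$. The latter implies $\int_E=\int_{\widetilde E}\delta_Y$, because $\delta_Y$ preserves weights. By base change, the composition in the statement is
$$\textstyle\int_E\rho\,\delta'=\int_{\widetilde E}\det H\cdot\delta_Z\,\delta'=\tilde\tau(\det H\cdot{-}).\qedhere$$
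\end{proof}

\subsection{A formula for the FJRW classes}
The derived critical locus $\Crit(W)$ has coordinates $x_i,\zeta_i$ with $Q\zeta_i=\partial_iW$. Consider the one-form
$$\vartheta=\sum_i\big((1-q_i)\zeta_i\,dx_i-q_ix_i\,d\zeta_i\big)=\zeta\,dx-dK,\qquad K=\sum_iq_ix_i\zeta_i .$$
Euler's identity says $QK=W$, so $Q\vartheta=0$. The form $\vartheta$ transforms by $\nu$, and its contraction with the Lie algebra of $\Gamma$ vanishes. Hence it is a $\nu$-valued one-form of degree $-1$ on $[\Crit(W)/\Gamma]$.

Pull $\vartheta$ back by the universal section over $\cX\times_SC$, and keep the component along the curve. This gives a class
$$\vartheta_C\in H^0\big(S,\cO_\cX\otimes F[-1]\big),\qquad F:=R\pi_*(\Omega_{C/S}\otimes\cK).$$
Its exponential is a class with coefficients in $\cO_\cX\otimes\Sym(F[-1])$.

On the moduli stack of spin curves, the Kodaira--Spencer map identifies $F$ with $\Omega_S$. So $\Sym(F[-1])$ computes Hodge cohomology. Serre duality gives an exact triangle $E\to U\to(E')^\vee$, and hence
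\begin{equation}\label{serre}
\DD\cong\bigotimes_j[\Fix(\gamma_j)]\quad\text{up to an even shift.}
\end{equation}
A state $\phi_j=f_j\,d\bx_{\gamma_j}$ contributes the function $f_j(x(p_j))$ on $\cX$, and $d\bx_{\gamma_j}$ trivializes the $j$-th factor of \eqref{serre}.

\begin{proposition}\label{prop-formula}
Up to a rescaling, $\Lambda_{g,r}(\phi_1,\dots,\phi_r)=\av\tau\big(e^{\vartheta_C}\phi_1\cdots\phi_r\big)$.
\end{proposition}
\begin{proof}
We use transgression of forms, as in \cite{PTVV}, and we let $d$ commute with $Q$. Consider pairs $(\varepsilon,\eta)$, where $\varepsilon$ is a $Q$-closed section of degree $-1$ of the cotangent complex $\LL_\cX$ and $\eta$ is a null-homotopy of its image in $\LL_{\cX/S}$. By the triangle $\cO_\cX\otimes\Omega_S\to\LL_\cX\to\LL_{\cX/S}$, such a pair defines a class in $H^{-1}(\cO_\cX\otimes\Omega_S)$. The class does not change if we add $(Q\varepsilon',\varepsilon')$, where $\varepsilon'$ is a section of $\LL_\cX$ of degree $-2$.

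A function or one-form $\Phi$ of character $\nu$ on $\Crit(W)$ pulls back to a section of $\cO_\cX\otimes\olog$ or $\LL_{\cX/S}\otimes\olog$. Write $\Phi_U$ for the sum of its residues at the markings. The residue theorem is a null-homotopy of the sum of residues $R\pi_*\olog\to\cO_S$. It gives an operation $\oint$ that commutes with $d_{\cX/S}$ and satisfies $Q\oint\Phi+\oint Q\Phi=\Phi_U$. In this notation $\widehat W=\oint W$.

\emph{Step 1. The pair $(\vartheta_U,\oint\vartheta)$ defines the class $\vartheta_C$.} The same recipe applies to any section of $\LL_{\cX\times_SC}\otimes\olog$, and gives a map
$$R\pi_*(\LL_{\cX\times_SC}\otimes\olog)\to\cO_\cX\otimes\Omega_S .$$
The complex $\LL_{\cX\times_SC}$ is the push-out of $\LL_\cX\leftarrow\Omega_S\to\LL_C$. On $\LL_\cX\otimes R\pi_*\olog$ the map is null-homotopic, by the residue theorem. So it factors through $\cO_\cX\otimes R\pi_*(\Omega_{C/S}\otimes\olog)$, and the induced map is the one for $\cX=S$. That map is the Kodaira--Spencer isomorphism.

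\emph{Step 2. A finite-dimensional model.} Add $(Q\varepsilon',\varepsilon')$ with $\varepsilon'=d\oint K$. Since $Q\oint K=K_U-\widehat W$, the pair becomes
$$\Big(\zeta_U\,dx_U-d\widehat W,\ \oint\zeta\,dx\Big).$$
The map that sends a section $\zeta$ of $\cV'$ to $(\zeta_U,\oint\zeta\,dx)$ is the Serre duality isomorphism from $E'$ to the fiber of $U^\vee\to E^\vee$. It takes $\sigma$ to $(dW_U,d_{Y/S}\widehat W)$. So we may compute with the resolution $E'=[U^\vee\oplus B^\vee\to A^\vee]$.

In this model, $\cO_\cX$ is generated over the functions on $A$ by $\xi,\zeta_B,\zeta_U$ in degree $-1$ and by $v$ in degree $-2$. We have $Q\xi=\beta$, $Q\zeta_B=\alpha$, $Q\zeta_U=\partial W_U$, and
$$\oint\zeta\,dx=\langle v,dx\rangle-\langle\zeta_B,d\xi\rangle .$$
Pass to Dolbeault resolutions, and lift this form to an absolute form by the Chern connections. Put $\Psi=d\widehat W-(\bar\partial+Q)\langle\zeta_B,\nabla\xi\rangle$. We obtain a representative of $\vartheta_C$ with
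\begin{equation}\label{horizontal}
\vartheta_C+\langle Qv,\nabla x\rangle\equiv\zeta_U\,dx_U-\Psi\pmod v .
\end{equation}
Up to signs, $\Psi$ is the sum of $\langle\nabla\alpha,\xi\rangle$, $\langle\zeta_B,\nabla\beta\rangle$ and $\langle\zeta_B,R_B\,\xi\rangle$, where $R_B$ is the curvature.

\emph{Step 3. The trace.} By \eqref{delta}, the trace begins by setting $v=0$ and multiplying by $\prod Qv$. By \eqref{horizontal}, this turns $e^{\vartheta_C}$ into the component of $e^{\zeta_Udx_U-\Psi}$ of top degree in $\nabla x$. The coefficient of $\prod\zeta_U$ in the latter exponential is $d\bx_U\,e^{-\Psi}$.

It remains to apply the trace of the Koszul complex of $(\beta,\alpha)$. In Dolbeault form, this trace multiplies by a rapidly decreasing element homotopic to $1$, takes the coefficient of $\prod\xi\prod\zeta_B$, and integrates over the fibers of $A$. So we integrate $\phi_1\cdots\phi_r$ against the coefficient of $\prod\xi\prod\zeta_B$ in
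$$\exp\Big(-\Psi-(\bar\partial+Q)\big(\langle\beta^*,\xi\rangle+\langle\zeta_B,\alpha^*\rangle\big)\Big).$$
This is the Berezin integral expression for $\cU$ \cite{MQ}, up to constant factors on the odd variables and on the holomorphic one-forms. Such factors contribute fixed constants raised to the powers $\operatorname{rank}A$, $\operatorname{rank}B$, $\dim U$ and $p$. Both sides are unchanged when an acyclic summand is added to $[A\to B]$. So the first two ranks enter only through $\chi(\cV)$, and the total factor is a rescaling.
\end{proof}

From now on we normalize $\Lambda$ by the formula of Proposition \ref{prop-formula}.

\section{Hochschild insertions}\label{sec-hh}

Put $M'=\Mbar_{g,r+1}$, with markings $p=p_0,p_1,\dots,p_r$. Let $\omega_p$ be the cotangent line of the coarse curve at $p$. Divisors such as $p$ are always taken on the coarse curve.

\subsection{The level}
A direct computation from \eqref{level} gives
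\begin{equation}\label{mu-h}
\mu^-\big(f\,d\bx_\gamma|\gamma\rangle\big)=\hc/2-h(f,\gamma).
\end{equation}

\begin{lemma}\label{lem-level}
For every $\gamma\in G$ we have $h(f,\gamma)\ge0$. Equality holds only if $f$ is constant and $\theta_i(\gamma)\in\{0,1-q_i\}$ for all $i$. The level of a Hochschild class is an integer.
\end{lemma}
\begin{proof}
Put $c_i=1-\theta_i-q_i$ if $\theta_i\ne0$, and $c_i=0$ otherwise. Every monomial $\prod x_i^{m_i}$ of $W$ satisfies $\sum m_ic_i\ge0$. Indeed, if it contains a variable with $\theta_i\neq0$, then $\sum_{\theta_i\ne0}m_i(1-\theta_i)$ is a positive integer, while $\sum m_iq_i=1$.

Number the variables so that $c_1\le\dots\le c_l<0$ are the negative $c_i$. For $e\le l$, at least $e$ of the partial derivatives of $W$ are nonzero on the span of the first $e$ coordinate axes, because the critical point is isolated. If $\partial_jW$ is one of them, then $W$ has a monomial $x_j\cdot m$ with $m$ a nonconstant monomial in $x_1,\dots,x_e$. It follows that $c_j>0$, so $j>l$. By nondegeneracy $m$ has at least two factors, so $c_j\ge2|c_e|$.

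We can therefore choose distinct indices $j_1,\dots,j_l$ with $c_{j_e}\ge2|c_e|$. Hence $\sum c_i>0$ unless all $c_i$ vanish. Finally, invariance of $f\partial_\gamma$ under $J$ and $\gamma$ shows that $\deg f-\sum_{\theta_i\ne0}q_i$ and $\sum\theta_i$ are integers.
\end{proof}

By \eqref{mu-h} and the duality of the residue pairing, all values of $\mu^-$ lie in $[-\hc/2,\hc/2]$.

\subsection{The action on the state space}\label{sec-operators}
Let $a=f\partial_\gamma$ have level $h$. Let $S$ now be the moduli stack of $\Gamma$-bundles with
$$\cK\cong\olog(-p)$$
and with monodromies $\gamma,\gamma_1,\dots,\gamma_r$. Replacing $L_i$ by $L_i(q_ip)$ identifies these bundles with spin structures of monodromy $\gamma J$ at $p$. So $S$ is again smooth and proper. Here $F=[\Omega_S\to\omega_p]$, in degrees $0$ and $1$.

The complex $E'$ is the fiber of the map from $R\pi_*(\cV^\vee\otimes\olog)$ to the space of leading coefficients at $p$. So the factor of \eqref{serre} at $p$ is replaced by
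$$\bigotimes_{\theta_i(\gamma)\ne0}L_i^\vee|_p\otimes\omega_p^{1-\theta_i(\gamma)},$$
of parity $n-N_\gamma$. Since $a$ is $G$-invariant, it transforms under $\Gamma$ by $\nu^e$, where $e=\deg f-\sum_{\theta_i\ne0}q_i$. We also have $\cK|_p=\omega_p$. So this factor and the line in which $f(x(p))$ takes values have product $\omega_p^h$. We obtain a class
\begin{equation}\label{insertion}
\tL(a;\phi_1,\dots,\phi_r):=\av\tau\big(e^{\vartheta_C}f(x(p))\,\phi_1\cdots\phi_r\big)\in H^*\big(M',\Sym(F[-1])\otimes\omega_p^h\big),
\end{equation}
where $F=[\Omega_{M'}\to\omega_p]$ on $M'$. The average is defined because the trace on forms commutes with contraction by a vector field that lifts to $S$.

For $(g,r)=(0,2)$, use the coordinate $w$ on $\mathbb P^1$ with $p=0$, $p_1=-1$ and $p_2=\infty$. Trivialize $\cK$ by $dw/(1+w)$, and $\omega_p$ by $dw$.

\begin{lemma}\label{lem-three}
For $(g,r)=(0,2)$ we have $\vartheta_C=0$, and $\tL(a;\phi_1,\phi_2)$ is the number described in \eqref{action}.
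\end{lemma}
\begin{proof}
As $\cK$ is trivial, we have a $G$-bundle, and $\gamma\gamma_1\gamma_2=1$. Each $L_i$ has degree zero, so
$$E=V_0\oplus\bigoplus_{j\in I_2}H^1(L_j)[-1],\qquad E'=V_0^\vee\oplus\bigoplus_{i\in I_1}H^1(L_i^\vee)[-1].$$
Thus $\cO_\cX$ is obtained from the Koszul resolution of $\Jac(W|_{V_0})$ by adjoining $\xi_j$ of degree $-1$ for $j\in I_2$, and $v_i$ of degree $-2$ for $i\in I_1$. The derivative of $\sigma$ along the constant sections is the Hessian. So $Q\xi_j=0$ and $Qv_i=\sum_j\partial_i\partial_jW|_{V_0}\,\xi_j$, in suitable bases.

The group generated by the three monodromies acts nontrivially on each $\xi_j$ and $v_i$. It also acts nontrivially on each product $\xi_j\xi_{j'}$, because $L_{j'}\cong L_j^\vee$ would force $j'\in I_1$. So the invariant elements of degree $-2$ lie in the Koszul resolution, which is exact in that degree. Since $\vartheta_C$ is an invariant element of $H^{-2}(\cO_\cX)\otimes H^1(\Omega_{\mathbb P^1})$, it vanishes.

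By \eqref{delta}, the trace is the residue on $V_0$ of $ff_1f_2$ times the coefficient of $\prod\xi_j$ in $\prod Qv_i$. This coefficient is the determinant in \eqref{action} if $|I_1|=|I_2|$, and zero otherwise.
\end{proof}

\begin{definition}
The action of $a$ on $\cH$ is defined by $(a\phi_1,\phi_2)=\tL(a;\phi_1,\phi_2)$.
\end{definition}

If the residue in \eqref{action} is nonzero, its argument has the degree of the Hessian of $W|_{V_0}$. This says exactly that $h+h(f_1,\gamma_1)+h(f_2,\gamma_2)=\hc$. By \eqref{mu-h}, \emph{the operator $a$ lowers $\mu^-$ by $h$}. Since $\mu^-(\one)=-\hc/2$, it follows that
\begin{equation}\label{kills-one}
a\one=0\qquad\text{if } h\ge1.
\end{equation}
The involution exchanging $p_1$ and $p_2$ acts on $\omega_p$ by $-1$, so $(a\phi_1,\phi_2)=(-1)^h(\phi_1,a\phi_2)$. For an untwisted class $f$, the values of $f(x)$ at the three markings agree in $H^0(\cO_\cX)$, in our trivialization of $\cK$. So multiplication by $f$ commutes with $a$, and their product is the operator of $fa$.

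The map $F\to\Omega_{M'}$ sends \eqref{insertion} to a class in Hodge cohomology, which we call its \emph{ordinary part}.

\begin{lemma}\label{lem-zero}
If $a$ has level zero, the ordinary part of $\tL(a;\phi_1,\dots,\phi_r)$ is $\Lambda_{g,r+1}(a\one,\phi_1,\dots,\phi_r)$. The unit class acts as the identity.
\end{lemma}
\begin{proof}
Let $\widetilde\cV=\bigoplus L_i(q_ip)$ be the associated spin structure. Then $\widetilde\cV'$ is obtained from $\cV'$ by the twists $(1-q_i)p$. The inclusions of sheaves induce a map $\cX\to\widetilde\cX$. It pulls the class $\vartheta_C$ of $\widetilde\cX$ back to the image of $\vartheta_C$ under $F\to\Omega_S$, because $\vartheta$ has weight one and vanishes on the Euler vector field.

By Lemma \ref{lem-level}, $f$ is constant and each $\theta_i(\gamma)$ is $0$ or $1-q_i$. If $\theta_i(\gamma)=0$, the twists add no sections to the $i$-th summands of $\cV$ and $\cV'$. If $\theta_i(\gamma)=1-q_i$, the old sections are the new ones that vanish at $p$. So Lemma \ref{lem-cut} applies with $U_0=\Fix(\gamma J)$, $\sigma_0=dW_{\gamma J}$ and $U_1=U_1'=0$.

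The isomorphism of determinants given by Serre duality is multiplicative in exact triangles of sheaves. The sheaves compared here differ only at $p$. So the two trivializations of determinant lines differ by a nonzero constant that depends only on $\gamma$. Hence the ordinary part is $\Lambda_{g,r+1}(b,\phi_1,\dots,\phi_r)$, where $b\in\cH_{\gamma J}$ is a multiple of $\det H\,d\bx_{\gamma J}$ that depends only on $a$.

For $a=1$ and $2g-2+r>0$, the $\Gamma$-bundle is pulled back from the stable curve obtained by forgetting $p$. This contraction changes neither $\cX$ nor $\tau$, and it is compatible with $\vartheta_C$. So $\Lambda_{g,r+1}(b,\phi_1,\dots,\phi_r)$ is the pull-back of $\Lambda_{g,r}(\phi_1,\dots,\phi_r)$. Thus $b$ is the flat identity $\one$. The case $(g,r)=(0,2)$ shows that the pairing is nondegenerate, by Lemma \ref{lem-three}, and that $1$ acts as the identity. For general $a$ it gives $(a\one,\phi)=\Lambda_{0,3}(b,\one,\phi)=(b,\phi)$, so $b=a\one$.
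\end{proof}

\subsection{An equivariant deformation}
Fix $k\ge-1$. Let $T\to M'$ be the divisor $(k+2)p$ in the universal coarse curve, and let $y$ be the tautological point of the curve over $T$. A local coordinate $w$ centered at $p$ identifies $\cO_T$ with $\cO_{M'}[y]/(y^{k+2})$.

\subsubsection{Line bundles on $T$}
For $e\in\mathbb Z$ and $b,c\in\C$, define a line bundle $\cO(e,b,c)$ on $T$ as follows. A section is given by a function $X_w$ for each coordinate $w$, subject to
$$X_w=\varphi'(0)^e\left(\frac{\varphi'(y)}{\varphi'(0)}\right)^{b}\left(\frac{\varphi(y)}{y\,\varphi'(0)}\right)^{-c}X_{\varphi(w)} .$$
The two fractions are power series in $y$ with constant term $1$, so their complex powers are defined. We call $(e,b,c)$ the \emph{type} of the section. We have
\begin{equation}\label{types}
\omega_p=\cO(1,0,0),\qquad \omega^{2}(p)|_y=\cO(1,2,1),\qquad \omega\big((k+2)p\big)|_y=\cO(-k-1,1,k+2).
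\end{equation}
For a section of the last bundle, the coefficient of $y^{k+1}$ is a residue, so it does not depend on $w$.

\subsubsection{The deformed $\Gamma$-bundle}
The line bundle $\cN=\cO(p-y)$ on the curve over $T$ is trivial at $y=0$, so it has canonical complex powers. Near $p$ the bundle $\cN^c$ is generated by $(1-y/w)^c$, and away from $p$ it is canonically trivial. Over $S\times_{M'}T$ we deform the $\Gamma$-bundle to
$$\cV_y=\bigoplus_iL_i\otimes\cN^{q_i},\qquad \cK_y=\olog(-y),\qquad \cV_y'=\bigoplus_iL_i^\vee\otimes\cK\otimes\cN^{1-q_i}.$$
Let $\DD_y$ be its determinant line.

\begin{lemma}\label{lem-anomaly}
There is an isomorphism $\DD_y\cong\DD_0\otimes\cO\big(0,\hc,\hc-h(1,\gamma)\big)$. It is the identity at $y=0$, and it is defined on the formal neighborhood of $p$.
\end{lemma}
\begin{proof}
Let $\ell$ be a line bundle near $p$ on the coarse curve. Twisting by $\cN^c$ changes the determinant of cohomology by the relative determinant $D(\ell,c)$ of the lattices $\ell\otimes\cN^c$ and $\ell$ in the space of Laurent series. A coordinate $w$ and a frame $\mathbf e$ of $\ell$ trivialize $D(\ell,c)$, by projection along the span of $w^{-1}\mathbf e,w^{-2}\mathbf e,\dots$. We claim that these trivializations define an isomorphism
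\begin{equation}\label{reldet}
D(\ell,c)\cong\big(\ell|_y\otimes\ell|_p^{-1}\big)^{-c}\otimes\cO\Big(0,-\frac{c(c-1)}2,-c^2\Big).
\end{equation}

Since $y$ is nilpotent, the transition functions of both sides are polynomials in $c$. So we may assume that $c$ is a positive integer. Then $D(\ell,c)$ is the determinant of the $(c-1)$-jets of $\ell(cp)$ at $p$, divided by the same determinant at $y$. Each of these is the fiber of $\ell(cp)^c\otimes\omega^{c(c-1)/2}$. The bases $\{w^j\}$ and $\{(w-y)^j\}$ with $0\le j<c$ differ by a unipotent matrix, so the trivializations agree. This proves \eqref{reldet}.

On the coarse curve, $L_i$ has the frame $w^{\theta_i}dw^{q_i}$ and $L_i^\vee\otimes\cK$ has the frame $w^{\theta_i'}dw^{1-q_i}$. Here $\theta_i'=1-\theta_i$ if $\theta_i\ne0$, and $\theta_i'=0$ otherwise. For a frame $w^\theta dw^c$ we have $\ell|_y\otimes\ell|_p^{-1}=\cO(0,c,-\theta)$. Divide \eqref{reldet} for $(\theta_i,q_i)$ by \eqref{reldet} for $(\theta'_i,1-q_i)$. The quotient has type
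$$\big(0,\ 1-2q_i,\ 1-2q_i+q_i\theta_i-(1-q_i)\theta_i'\big).$$
Now sum over $i$ and use $\sum_i\big((1-q_i)\theta_i'-q_i\theta_i\big)=h(1,\gamma)$.
\end{proof}

The line in which $f(x(p))$ takes values changes by $\cN|_p^{\deg f}=\cO(0,0,-\deg f)$. The other insertions are unaffected. So formula \eqref{insertion}, applied to $\cV_y$, defines a class
\begin{equation}\label{deformed}
\tL_y(a;\phi_1,\dots,\phi_r)\in H^*\big(T,\ \Sym(F_y[-1])\otimes\cO(h,\hc,\hc-h)\big).
\end{equation}
Here $F_y=[\Omega_{M'}\to\omega^2(p)|_y]$, and the map evaluates a quadratic differential at $y$. At $y=0$ we recover $\tL$.

\subsubsection{Restriction to the boundary}
\begin{lemma}\label{lem-split}
The pull-back of $\tL_y$ under a gluing map is obtained by inserting $\sum_\alpha\phi^\alpha\otimes\phi_\alpha$ at the two branches of the node. If the node is separating, the part containing $p$ carries $\tL_y$ and the other part carries $\Lambda$.
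\end{lemma}
\begin{proof}
Consider a node with monodromy $\gamma'$, and let $\widetilde\cX$ belong to the partial normalization. Sections on the nodal curve are the sections on the normalization whose values on the two branches agree. So Lemma \ref{lem-cut} applies with $U_0=\Fix(\gamma')^2$, $\sigma_0=dW_{\gamma'}\times dW_{\gamma'}$, and the diagonals $U_1$ and $U_1'$. The matrix $H$ is a matrix of difference quotients of $dW_{\gamma'}$, chosen equivariantly.

The class $\vartheta_C$ is compatible with pull-back to the normalization. The corresponding map on $F_y$ is the restriction of forms to the boundary divisor. As in Lemma \ref{lem-zero}, the trivializations of the determinant lines differ by a constant that depends only on $\gamma'$. The isomorphism of Lemma \ref{lem-anomaly} is not affected, since it is local at $p$.

Now take the average, counting the components over the boundary divisor with their multiplicities. This projects $\det H$ to its $G\times G$-invariant part. At a separating node the monodromy is determined. At a nonseparating node, each $\gamma'$ accounts for the fraction $1/|G|$ of the degree, which is compensated by the factor $|G|^g$ in $\av$. So the lemma holds with some tensor $\Delta\in\cH\otimes\cH$ that does not depend on $g$, $r$ or the insertions. The same argument applies to $\Lambda$, with the same $\Delta$. Applying it to $\Lambda_{0,4}(\phi,\one,\one,\phi')=(\phi,\phi')$, we see that $\Delta$ is the inverse of the pairing.
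\end{proof}

\begin{lemma}\label{lem-bubble}
For $(g,r)=(0,2)$, in the coordinate $w$ of Section \ref{sec-operators},
$$\tL_y(a;\phi_1,\phi_2)=(1+y)^{-\hc/2-\mu^-(\phi_1)}\,(a\phi_1,\phi_2).$$
\end{lemma}
\begin{proof}
The function $1-y/w$ generates $\cN$ on all of $\mathbb P^1$, so it identifies $\cV_y$ with $\cV$. Its values at $p_1$ and $p_2$ are $1+y$ and $1$. The insertions therefore change by the factor $(1+y)^{\deg f_1}$.

The same identification trivializes each $D(\ell,c)$, by projection along the sections that are regular away from $p$. Suppose that $\ell$ has the frame $w^\theta dw^c$ at $p$, and let $\theta^1$ be its order of vanishing at $p_1$. Then this trivialization is the one defined by the frame
$$(1+w)^{\theta^1}\,w^\theta\Big(\frac{dw}{1+w}\Big)^{c},$$
since an integer power of $w$ times this frame generates $\ell$ away from $p$. By \eqref{reldet}, it is $(1+y)^{-c(\theta^1-c)}$ times the standard trivialization. So the determinant line contributes the exponent
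$$\sum_i\Big(-q_i\big(\theta_i(\gamma_1)-q_i\big)+(1-q_i)\big(\theta'_i(\gamma_1)-1+q_i\big)\Big)=h(1,\gamma_1)-\hc .$$
The total exponent is $h(f_1,\gamma_1)-\hc$. By \eqref{mu-h}, it equals $-\hc/2-\mu^-(\phi_1)$.
\end{proof}

\section{Schiffer variations and Virasoro constraints}\label{sec-bott}

Assume $2g-2+r>0$, so that $M'$ is the universal curve over $M=\Mbar_{g,r}$.

\subsection{A residue formula}
\subsubsection{Equivariant forms}
We regard one-forms on $M'$ as quadratic differentials. The \emph{Schiffer variation} at $y$ is the vector field whose contraction is
$$\imath(\cQ)=\frac{w\,\cQ}{dw^2}\bigg|_{w=y}.$$
The cohomology of $\Sym(F_y[-1])$ is computed by smooth forms on $M'$ with coefficients in $\cO_T[\lambda]$, with the differential
$$\mathbf d=\bar\partial+\lambda\,\imath .$$
By \eqref{types}, the variable $\lambda$ has type $(-1,-2,-1)$. The ordinary part of a class is obtained by setting $\lambda=0$.

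For $0\le j\le r$, choose a smooth family $\cQ_j$ of sections of $\Omega_{C/M'}\otimes\olog(p_j)$ with leading term $(dw_j/w_j)^2$ at $p_j$. Then $\bar\partial\cQ_j$ is a $(1,1)$-form on $M'$. The bundle $\pi_*(\Omega_{C/M'}\otimes\olog(p_j))$ is the cotangent bundle of the moduli space of curves with a nonzero tangent vector at $p_j$, modulo scaling. So $\bar\partial\cQ_j$ represents the Atiyah class of the cotangent line at $p_j$. We scale the Kodaira--Spencer isomorphism by a constant so that $\bar\partial\cQ_j$ represents $\psi_j$; this amounts to a rescaling of $\Lambda$.

For $j\ge1$ put $\tpsi_j=\bar\partial\cQ_j+\lambda\,\imath(\cQ_j)$. For $j=0$ this expression has a pole at $y=0$, and we put instead
$$u=y\,\bar\partial\cQ_0+\lambda\,\frac{w^2\cQ_0}{dw^2}\bigg|_{w=y}.$$
These forms are $\mathbf d$-closed. The $\tpsi_j$ have type $(0,0,0)$. The form $u$ has type $(-1,0,1)$, and $u\equiv\lambda$ modulo $y$.

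\subsubsection{The zero locus}
Let $Z\subset M'$ be the disjoint union of the sections $D_1,\dots,D_r$ and the locus of nodes. This is the locus where $p$ lies on a rational component with three special points. On that component we use the coordinate $w$ with $p=0$ and the other two points at $-1$ and $\infty$. The quadratic differentials with a normalized double pole at $\infty$, $-1$ or $0$, and at most simple poles at the other two points, are respectively
$$\frac{dw^2}{w(1+w)},\qquad-\frac{dw^2}{w(1+w)^2},\qquad\frac{dw^2}{w^2(1+w)}.$$
So on $Z$ we have
\begin{equation}\label{weights}
\lambda=(1+y)u,\qquad\tpsi_{\infty}=u,\qquad\tpsi_{-1}=-\frac u{1+y},
\end{equation}
where $\tpsi_\infty$ and $\tpsi_{-1}$ are the equivariant cotangent classes of the rational component at these two points.

A quadratic differential on this component with only simple poles at the three points is zero. Therefore $\imath$ vanishes along $Z$ for all $y$, and the cotangent classes on the rest of the curve restrict to the ordinary classes $\psi$.

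The map $\imath$ extends to the logarithmic cotangent bundle $\pi_*(\omega\otimes\olog)$, so the vector field is tangent to every branch of the boundary. The residue of a logarithmic form along the branch of a node is the leading coefficient of its double poles at that node. So the equivariant first Chern class of the normal line is minus the sum of the two equivariant cotangent classes at the node. On $D_j$, put $p_j$ at $-1$. On the double cover of the locus of nodes, attach the branches $+$ and $-$ of the rest of the curve at $-1$ and $\infty$. The equivariant Euler classes of the normal bundles are then
\begin{equation}\label{euler}
e_{D_j}=-(\psi_j+u),\qquad e_{\rm node}=\Big(\psi_+-\frac u{1+y}\Big)(\psi_-+u).
\end{equation}
In the first formula, $\psi_j$ is the class on $D_j\cong M$.

The following is the form of Bott's formula \cite{Bo} that we need. The use of the Koszul complex in its proof goes back to Carrell and Lieberman \cite{CL}.

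\begin{lemma}\label{lem-bott}
Let $\Xi$ be a $\mathbf d$-closed form of type $(-k-1,1,k+2)$. Then
$$\int_{M'}[y^{k+1}\lambda^0]\,\Xi=\int_Z[y^{k+1}\lambda^0]\,\frac{\Xi|_Z}{e_Z},$$
where the brackets denote a coefficient and $1/e_Z$ is expanded in negative powers of $\lambda$.
\end{lemma}
\begin{proof}
Invert $\lambda$. By \eqref{types}, both coefficients are independent of the coordinate. The left side vanishes on exact forms and exact currents, because $\imath$ lowers the holomorphic degree.

At $y=0$, the map $\imath$ is the projection $\Omega_{M'}\to\omega_{M'/M}(\sum D_j)$, which is surjective outside $Z$. Along $Z$ the vector field vanishes, and by \eqref{euler} its linear part in the normal directions is invertible. So its normal components generate the ideal of $Z$ and form a regular sequence. It follows that restriction $i^*$ from the Koszul complex of $\lambda\imath$ to the forms on $Z$ is a quasi-isomorphism of complexes of sheaves.

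The push-forward of currents $i_*$ commutes with $\mathbf d$ and preserves integrals. By the Poincar\'e--Lelong formula, the current of a boundary branch is $\mathbf d$-cohomologous to the equivariant Chern form of its line bundle. Each component of $Z$ is such a branch or, on a double cover of a neighborhood, a transversal intersection of two. Hence $i^*i_*$ is multiplication by $e_Z$. So $\Xi$ is cohomologous to $i_*(\Xi|_Z/e_Z)$.
\end{proof}

\subsection{A proof of Theorem \ref{thm-main}}
By Lemma \ref{lem-real}, it is enough to treat $L_k^-[a]$. Write $\mu=\mu^-$. We show that the coefficient of $\hbar^{2g-2}$ in $\cA_{W,G}^{-1}L_k^-[a]\cA_{W,G}$ with insertions $\tau_{\ell_1}(\phi_1),\dots,\tau_{\ell_r}(\phi_r)$ vanishes.

\subsubsection{The stable range}
Let $2g-2+r>0$. Define
\begin{equation}\label{kernel}
u^{k+h+s}\lambda^{1-s}:=\sum_{j=0}^{k+1}\binom{k+h+s}{j}(u-\lambda)^j\lambda^{k+h+1-j}.
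\end{equation}
The binomial series terminates because $u-\lambda$ is divisible by $y$. It is a polynomial in $\lambda$ because $h\ge0$. It is $\mathbf d$-closed, and it has type $(-k-h-1,\,2s-2,\,k+h+2s-1)$. Since $2s=3-\hc$, it follows from \eqref{deformed} that
$$\Xi=\tL_y(a;\phi_1,\dots,\phi_r)\cdot\prod_{j=1}^r\tpsi_j^{\,\ell_j}\cdot u^{k+h+s}\lambda^{1-s}$$
has type $(-k-1,1,k+2)$. We compute the terms in Lemma \ref{lem-bott}, multiplied by $(k+1)!$. We use
$$(k+1)!\,[y^{k+1}](1+y)^{-x}=(-1)^{k+1}(x)_{k+1}.$$

\emph{The integral over $M'$.} If $h\ge1$, then \eqref{kernel} is divisible by $\lambda$, and the integral is zero. If $h=0$, the value of \eqref{kernel} at $\lambda=0$ is $\binom{k+s}{k+1}(y\psi_0)^{k+1}$. By Lemma \ref{lem-zero} and \eqref{kills-one}, in both cases we get
\begin{equation}\label{bulk}
(-1)^h(s)_{k+1}\Big\langle\tau_{k+h+1}(a\one)\prod_j\tau_{\ell_j}(\phi_j)\Big\rangle_g .
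\end{equation}

\emph{The section $D_j$.} On $Z$ we may take the coefficient of $u^0$ in place of $\lambda^0$. By \eqref{weights}, the form \eqref{kernel} restricts to $u^{k+h+1}(1+y)^{1-s}$. Note that $1-s-\hc/2=-\frac12$. By Lemmas \ref{lem-split} and \ref{lem-bubble},
$$\frac{\Xi|_{D_j}}{e_{D_j}}=\Lambda_{g,r}(\phi_1,\dots,a\phi_j,\dots,\phi_r)\prod_{i\ne j}\psi_i^{\ell_i}\cdot(1+y)^{-\mu(\phi_j)-\ell_j-\frac12}\cdot\frac{(-1)^{\ell_j+1}u^{\ell_j+k+h+1}}{u+\psi_j}.$$
The coefficient of $u^0$ in the last factor is $(-1)^{k+h+1}\psi_j^{\ell_j+k+h}$, or zero if the exponent is negative. So the contribution is
\begin{equation}\label{section}
(-1)^h\big(\mu(\phi_j)+\ell_j+\tfrac12\big)_{k+1}\Big\langle\tau_{\ell_j+k+h}(a\phi_j)\prod_{i\ne j}\tau_{\ell_i}(\phi_i)\Big\rangle_g .
\end{equation}

\emph{The nodes.} The source of $\gl$ is a double cover of the locus of nodes. On it, the same lemmas give
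$$\frac{\Xi}{e_{\rm node}}=\sum_\alpha\Lambda(\phi_1,\dots,\phi_r,\phi^\alpha,a\phi_\alpha)\prod_l\psi_l^{\ell_l}\cdot\frac{(1+y)^{-\mu_\alpha-\frac12}\,u^{k+h+1}}{\big(\psi_+-\frac u{1+y}\big)(\psi_-+u)} .$$
The coefficient of $u^0$ in the fraction is
$$\sum_{i+j=k+h-1}(-1)^{j+1}(1+y)^{-\mu_\alpha+i+\frac12}\,\psi_+^i\psi_-^j .$$
Since $(-1)^{j+k}=(-1)^{h+i+1}$, the contribution is
\begin{equation}\label{node}
\frac{(-1)^h}2\sum_{i+j=k+h-1}\sum_\alpha(-1)^{i+1}\big(\mu_\alpha-i-\tfrac12\big)_{k+1}\int_M\gl_*\Big(\psi_+^i\psi_-^j\,\Lambda(\phi_1,\dots,\phi_r,\phi^\alpha,a\phi_\alpha)\Big)\prod_l\psi_l^{\ell_l}.
\end{equation}

By Lemma \ref{lem-bott}, \eqref{bulk} is the sum of the terms \eqref{section} and \eqref{node}. After cancelling $(-1)^h$, this is exactly the vanishing of the required coefficient.

\subsubsection{The unstable range}
If $2g-2+r\le0$, only the first term and the last two terms of Definition \ref{def-op} can contribute. They vanish unless $h=0$ and $(g,r)$ is $(0,2)$ or $(1,0)$.

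For $(g,r)=(0,2)$ they also vanish unless $k=-1$. In that case they cancel, because $\Lambda_{0,3}(a\one,\phi_1,\phi_2)=(a\phi_1,\phi_2)$ by Lemma \ref{lem-zero}.

For $(g,r)=(1,0)$, a spin structure on a one-pointed curve of genus one has monodromy $J$. Since $a\one\in\cH_{\gamma J}$, only $a=1$ contributes. The class $\Lambda_{1,1}(\one)$ has degree zero, and it equals $\chi_{W,G}$ by the gluing axiom. So $\langle\tau_{k+1}(\one)\rangle_1=\delta_{k,0}\,\chi_{W,G}/24$, and the first term cancels the constant. \qed

\begin{remark}
For $W=x^2$ and $a=1$ we have $s=\frac32$ and $\mu=0$. The identity between \eqref{bulk}, \eqref{section} and \eqref{node} is then the Virasoro form of the Witten--Kontsevich theorem, which gives a check on the signs.
\end{remark}

\subsection{A proof of Theorem \ref{thm-class}}
The equation $a\one=0$ is \eqref{kills-one}. Take $k=-1$, so that $T=M'$ and the Schiffer variation is tangent to the fibers of $M'\to M$. The pull-back of any $\bar\partial$-closed form $\eta$ on $M$ is then $\mathbf d$-closed. Apply Lemma \ref{lem-bott} to
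$$\Xi=\tL(a;\phi_1,\dots,\phi_r)\,\lambda^h\,\eta .$$
The integral over $M'$ vanishes, since $h\ge1$. The contributions of $Z$ are \eqref{section} and \eqref{node} with $k=-1$ and all $\ell_j=0$, and with the extra factor $\eta$ under the integrals. So the two sides of the asserted relation have the same pairing with every class in $H^*(M)$. They are equal by Poincar\'e duality. The relation for $\bar a$ follows from Lemma \ref{lem-real}. \qed

\subsection{A proof of Corollary \ref{cor-main}}
Part (1) is the equation $L_k^+[1]\cA_{W,G}=0$.

For part (2), it is enough to treat $L^-$. Consider the infinitesimal symplectic operators
$$\mathcal L_k(\phi z^m)=\big(\mu^-(\phi)+m+\tfrac12\big)_{k+1}\,\phi z^{m+k}$$
on $\cH(\!(z^{-1})\!)$. The operator $z^ha$ commutes with them, because $a$ lowers $\mu^-$ by $h$. It is self-adjoint for the symplectic form, because $(a\phi_1,\phi_2)=(-1)^h(\phi_1,a\phi_2)$. Up to a constant, $L_k^-[a]$ is the quantization \cite{Gi} of $\mathcal L_k\,z^ha$. Since $f$ and $a$ commute, the relation holds up to an additive constant. Both sides annihilate $\cA_{W,G}$, so this constant is zero.

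For part (3), let $G\le{\rm SL}_n(\C)$. Then $f\partial_\gamma\mapsto f\,d\bx_\gamma|\gamma\rangle$ is an isomorphism $\cB\to\cH$, and $d\bx|J^0\rangle$ is a state. By \eqref{action}, the class $f\partial_\gamma$ sends this state to a nonzero multiple of $f\,d\bx_\gamma|\gamma\rangle$. So the action is faithful. The first-order terms with large $m$ in Definition \ref{def-op} determine the operator $a$, which gives the linear independence. \qed

\end{document}
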